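\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\seq}{\subseteq}
\newcommand{\stm}{\setminus}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent #1.\ \emph{#2.}}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\title[Near-critical pairs in arbitrary groups]
  {Near-critical pairs in arbitrary groups\\ and the stability of
   Kemperman's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Critical pairs, product set, stability, Kemperman's theorem,
  Kneser's theorem}
\subjclass[2020]{Primary: 11P70; secondary: 11B30, 20D60, 05C25}

\begin{document}

\begin{abstract}
Pairs of finite sets with $|AB|<|A|+|B|$ were classified by Kemperman in
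abelian groups and by DeVos in all groups. We show that this classification
is stable, with a linear error term. If $|AB|\le|A|+|B|+r$ in any group, then
either changing $O(r)$ elements makes $(A,B)$ such a pair, or changing $O(r)$
elements makes $AB$ a union of cosets of subgroups of order greater than $r$.
The implied constant is absolute, and the sizes of $A$ and $B$ are
unrestricted.
\end{abstract}

\maketitle

\section{Overview of the paper}

For subsets $A$ and $B$ of a group $G$, write
$$ AB:=\{ab\colon a\in A,\ b\in B\}. $$
A pair of finite non-empty sets is \emph{critical} if $|AB|<|A|+|B|$.
Kemperman \cite{K2} determined the critical pairs of every abelian group, and
Lev \cite{L} recast the answer as a recursion which starts from an elementary
pair in a quotient and descends into a subgroup. DeVos \cite{D} determined
the critical pairs of every group. We ask how much of this survives when
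\begin{equation}\label{e:r}
  |AB|\le|A|+|B|+r,
\end{equation}
with $r$ arbitrary.

Our main result, Theorem~\ref{t:main}, says that a pair satisfying
\eqref{e:r} is within $O(r)$ of a critical pair, unless its product set is
within $O(r)$ of a union of large cosets. The proof is a descent through
subgroups, in the direction taken in \cite{L}. It is driven by
Theorem~\ref{t:vosper}, according to which large sets satisfy \eqref{e:r} for
only two reasons: a large subgroup, or a progression in a cyclic or dihedral
quotient.

Section~\ref{s:prel} contains the known tools. Section~\ref{s:intro} reviews
earlier work on \eqref{e:r} and defines progression pairs. The results are
stated in Section~\ref{s:res} and proved in Section~\ref{s:proofs}, except
for a lemma on cuts in Cayley graphs, which occupies the Appendix.

\section{Preliminaries: theorems of Kemperman and DeVos}\label{s:prel}

In the next two theorems $A$ and $B$ are finite non-empty subsets of a group.

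\begin{known}[Kemperman \cite{K1}]\label{t:K}
Every element of $AB$ has at least $|A|+|B|-|AB|$ representations as $ab$
with $a\in A$ and $b\in B$.
\end{known}

\begin{known}[DeVos \cite{D}]\label{t:D}
There is a finite subgroup $H$ such that $|AB|\ge|A|+|B|-|H|$ and $AB$ is a
union of cosets of conjugates of $H$.
\end{known}

Theorem~\ref{t:D} is the non-abelian form of Kneser's theorem. A left coset
is a right coset of a conjugate subgroup, so no side need be specified.

We use the symmetric language of \cite{BDM,D}. A \emph{trio} is a triple
$T=(A,B,C)$ of non-empty subsets of $G$ with $1\notin ABC$, two of which are
finite and the third cofinite. Its \emph{deficiency} is
$$ \delta(T):=|A|+|B|+|C|-|G|, $$
where $|X|-|G|$ stands for $-|G\stm X|$ when $X$ is the cofinite member. The
trio is critical if $\delta(T)\ge1$. Deficiency is preserved by cyclic
shifts, by the \emph{inversion} $T\mapsto(C^{-1},B^{-1},A^{-1})$, and by
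\emph{translations} $T\mapsto(xAy^{-1},yBz^{-1},zCx^{-1})$. The distance
between two trios is the total size of the three symmetric differences.

Fix a finite non-empty set $B$ and $b\in B$. For $Y$ finite or cofinite, let
$$ \delta(Y)=\delta_B(Y):=|B|-|YB\stm Yb|,\qquad Y^*:=(G\stm YB)^{-1}. $$
If $Y$ and $Y^*$ are non-empty, then $(Y,B,Y^*)$ is a trio of deficiency
$\delta(Y)$. We have $\delta(gY)=\delta(Y)$, and $\delta$ is supermodular:
\begin{equation}\label{e:super}
  \delta(Y\cup Y')+\delta(Y\cap Y')\ge\delta(Y)+\delta(Y').
\end{equation}
Every $x\in YB$ has at least $\delta(Y)$ representations; for cofinite $Y$,
apply Theorem~\ref{t:K} to $B$ and $Y^*\cup\{x^{-1}\}$. For $B\ne G$, let
$k(B)$ be the largest deficiency of a trio having $B$ as a member.

The following two lemmas belong to the isoperimetric method of Hamidoune
\cite{H} and Olson \cite{O}.

\begin{lemma}\label{l:atom}
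Among the trios $(Y,B,Z)$ with $|Y|,|Z|\ge s$, choose one of largest
deficiency, and subject to this with $\min\{|Y|,|Z|\}$ least. If
$|Y|\le|Z|$, then $gY=Y$ whenever $|Y\cap gY|\ge s$. In particular, $k(B)$ is
attained by a trio in which $Y$ or $Z$ is a finite subgroup.
\end{lemma}

\begin{proof}
We have $\delta(Y\cap gY)\le\delta(Y)$, so $\delta(Y\cup gY)\ge\delta(Y)$ by
\eqref{e:super}. Hence $|(Y\cup gY)^*|\ge|Z|-|gY\stm Y|\ge s$. Both
inequalities for $\delta$ are therefore equalities, and $Y\cap gY=Y$ by
minimality. For the last claim take $s=1$ and translate so that $1\in Y$.
\end{proof}

Let $X$ be a finite set containing $1$, and $M:=\gen X$. The \emph{pieces} of
$B$ are its non-empty intersections with right cosets of $M$. A finite
non-empty subset $V$ of such a coset is \emph{open} if $XV$ is not the whole
coset, and its \emph{boundary} is $|XV\stm V|$. The boundaries of the pieces
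of $B$ add up to $|X|-\delta(X)$.

\begin{lemma}\label{l:olson}
\emph{(i)} If $V$ is open, then for some finite subgroup $Q\ne M$ of $M$,
$$ |XV\stm V|\ge\min\{|QX|,|XQ|\}-|Q|\ge|X|/2. $$
\emph{(ii)} If $M$ is finite, and $V$ is a piece of $B$ such that no other
piece is open, then $\delta(M)-\delta(X)=|XV|-|X|\ge0$.
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{l:atom} to the set $X$ in the group $M$, noting
that $X$ meets at least two cosets of $Q$. For (ii), use
$|MB\stm XB|=|M|-|XV|$.
\end{proof}

\section{Introduction: beyond critical pairs}\label{s:intro}

In abelian groups, Grynkiewicz \cite{G1} extended Kemperman's classification
to the case $r=0$ of \eqref{e:r}. In groups of prime order, Serra and Z\'emor
\cite{SZ} (for $A=B$) and Grynkiewicz \cite{G3} allow $r$ to be a small
multiple of the least of $|A|$, $|B|$ and $|G\stm AB|$. For compact abelian
groups there are stability theorems of Tao \cite{T}, Christ and Iliopoulou
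\cite{CI}, and Griesmer \cite{Gr}, and Jing and Tran \cite{JT} treat
connected non-abelian groups. B\"or\"oczky, P\'alfy and Serra \cite{BPS}
study \eqref{e:r} in torsion-free groups, when one of the sets has at least a
constant times $r^6$ elements. In a general group, the theorem of Breuillard,
Green and Tao \cite{BGT} applies when $|A|$ and $|B|$ are comparable, and
describes the sets up to bounded factors.

The non-abelian substitute for a pair of arithmetic progressions is as
follows; compare \cite{B,D}. Let $M\le G$ have a finite normal subgroup $N$
such that either $M/N$ is cyclic, generated by $uN$, or $M/N$ is dihedral,
generated by a rotation $uN$ and a reflection $\tau N$. Put $F:=N$ in the
first case and $F:=N\cup\tau N$ in the second. Exponents of $u$ are read
modulo the order of $uN$. An \emph{arc} is a finite interval of exponents or
the complement of one, and $u^I:=\{u^i\colon i\in I\}$. A \emph{progression
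pair} with \emph{kernel} $F$ is a pair
$$ (xu^IF,\ Fu^Jy), $$
where $x,y\in G$ and $I,J$ are finite arcs. Its product has at most
$(|I|+|J|-1)|F|$ elements, so it is critical. The inverse of $Fu^J$ has the
same form as $Fu^J$, possibly with a different reflection.

\section{Summary of results}\label{s:res}

\begin{theorem}\label{t:main}
There is an absolute constant $K$ with the following property. Let $A$ and
$B$ be finite non-empty subsets of a group, satisfying \eqref{e:r} with an
integer $r\ge1$. Then at least one of the following holds:
\begin{itemize}
\item[(i)] $|AB\sd S|\le Kr$, where $S$ is a (possibly empty) union of cosets
  of finite subgroups of order greater than $r$;
\item[(ii)] there is a critical pair $(A',B')$ with
  $$ |A\sd A'|+|B\sd B'|+|A'B'\stm AB|\le Kr. $$
\end{itemize}
\end{theorem}

The failure of (i) plays the part of the aperiodicity assumption in
Kemperman's theorem. Under it, the classifications of \cite{K2,D} describe
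every pair satisfying \eqref{e:r}, up to $O(r)$ elements.

The order of the error is best possible, as one sees by deleting $r$ points
from the middle of a long interval in $\Z$. Alternative (i) cannot be
dropped: take $A=B=\{0,1,3\}\times H$ in $\Z\times H$, with $H$ large. Nor can
one ask that $S$ be invariant on one side under a single subgroup, in view of
$A=H\cup aH$, $B=H\cup Hb$ in the free product $H*\gen a*\gen b$. We do not
classify the pairs falling under (i), and our proof gives no numerical value
for $K$.

The second theorem needs no aperiodicity assumption. It is an analogue, for
all groups and all $r$, of the theorems of Hamidoune and Plagne \cite{HP}
sharpened in \cite[Theorems 3 and 4]{L}.

\begin{theorem}\label{t:vosper}
There is an absolute constant $K_0$ with the following property. Let $A$ and
$B$ be finite non-empty subsets of a group $G$, satisfying \eqref{e:r} with
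$r\in\Z$, such that $AB\ne G$ and $|B|\le2|G|/5$. Let $h$ be the supremum of
the orders of the finite subgroups $H$ for which one of $HB$ and $BH$ is a
proper subset of $G$ of size at most $|H|+|B|+r$. If
$$ \min\{|A|,|B|,|G\stm AB|\}>K_0(h+|r|), $$
then $(A,B)$ is obtained by removing at most $K_0(h+|r|)$ elements from a
progression pair whose kernel has order at most $K_0(h+|r|)$.
\end{theorem}

\begin{corollary}\label{c:tf}
There is an absolute constant $K$ such that, if subsets $A,B$ of a
torsion-free group satisfy \eqref{e:r} with $r\ge-1$ and $|A|,|B|\ge K(r+2)$,
then for some $x,y,u$,
$$ A\seq\{xu^i\colon0\le i\le|A|+r\},\qquad
   B\seq\{u^iy\colon0\le i\le|B|+r\}. $$
\end{corollary}

\begin{corollary}\label{c:prim}
There is an absolute constant $c>0$ with the following property. Consider a
digraph of composite order $n$ and out-degree $1\le d\le2n/5-1$, without
loops, whose automorphism group is primitive on the vertices. If the vertices
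are partitioned into $Y,W,Z$, where $Y$ and $Z$ are non-empty and no edge
goes from $Y$ to $Z$, then
$$ |W|\ge d-1+c\min\{|Y|,|Z|,d\}. $$
\end{corollary}

\section{Proofs}\label{s:proofs}

We argue by contradiction, passing to an ultraproduct of counterexamples in
which the constant tends to infinity. Sets are internal unless stated
otherwise, and ``finite'' and ``generated'' have their internal meanings. We
write $x=O(y)$ or $y\gtrsim x$ if $|x|\le cy$ for a standard $c$, and
$x=o(y)$ or $y\gg x$ if this holds for every standard $c>0$. We write
$x\asymp y$ if $x\gtrsim y\gtrsim x$. ``Bounded'' means $O(1)$.

\begin{lemma}\label{l:cut}
Let $X\ni1$ be a set of size $s$, and put $M:=\gen X$ and $S:=X\cup X^{-1}$.
Suppose that a finite set $V\seq M$ satisfies $|V|,|M\stm V|\gg s$ and
$|XV\stm V|=O(s)$. Then $|S^j|=O(s)$ for each standard $j$. The group $M$ is
as in Section~\ref{s:intro} with $|F|=O(s)$, and its elements of bounded
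$S$-length are exactly those of the cosets $Fu^i$ with $i=O(s/|F|)$.
Moreover, $V$ differs in $O(s)$ elements from a union of $O(1)$ sets $Fu^J$,
with $J$ an arc.
\end{lemma}

This is proved in the Appendix.

\begin{lemma}\label{l:partner}
Let $G=M$ be as in Section~\ref{s:intro}, and let $B\seq Fu^J$ miss at most
$\eta$ elements of $Fu^J$, where $\eta\ge|F|$. If $\delta(Y)\ge-O(\eta)$ and
$|B|,|Y|,|Y^*|\gg\eta$, then $Y$ is obtained by removing $O(\eta)$ elements
from a set $u^IF$, with $I$ an arc.
\end{lemma}

\begin{proof}
Say that the elements of $u^iF$ have position $i$. The positions $i$ with
$x\in u^iFu^J$ form an arc of length $|J|$, the \emph{window} of $x$. Each
arc of this length is the window of $|F|$ elements. Thus
$$ |YB\stm Yb|=\Delta-|YFu^J\stm YB|,\qquad \Delta:=\sum_i|u^iF\stm Y|, $$
where $i$ runs over the midpoints of the windows containing an element of
$Y$. If $x\in YFu^J\stm YB$, then the window of $x$ contains between $1$ and
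$\eta$ elements of $Y$; call such windows \emph{poor}. Each element of $Y$
lies in the windows of at most $\eta$ such $x$.

Take a largest family of poor windows sharing no element of $Y$, and let
$\ell$ be its size. Some $\ell+1$ elements of $Y$ meet all poor windows, so
$\Delta\le|B|+O((\ell+1)\eta)$. No position lies in three windows of the
family, and at least $\lfloor|J|/2\rfloor$ positions of each are counted in
$\Delta$. Hence $\Delta\gtrsim\ell|B|$. It follows that $\ell=O(1)$ and
$\Delta\le|B|+O(\eta)$. As $|Y^*|\gg\eta$, some window misses $Y$. The gap of
$Y$ containing it contributes $(|J|-1)|F|$ to $\Delta$, so all other missing
elements number $O(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vosper}]
Let $\rho:=h+|r|$. In the ultraproduct $K_0$ is unbounded; fix $s_0$ with
$\rho\ll s_0\ll K_0\rho$. It suffices to reach the conclusion with error
$O(s_0)$. By Lemma~\ref{l:atom}, $k(B)\le h$. Let $X$ be the smaller set given
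by that lemma for $s_0$. Until the last step, replace $B$ by $B^{-1}$ if
necessary, so that $X$ stands on the left. Translate so that $1\in X$, and
put $s:=|X|$ and $M:=\gen X$. Then $-r\le\delta(X)\le h$.

\step1{Periods of $XB$}
No finite subgroup $P$ of order $\gg\rho$ satisfies $XPB=XB$. Indeed,
Lemma~\ref{l:atom} applied to $PB$ would give a subgroup $H$ which forms with
$PB$ a trio of deficiency at least $\max\{|P|,\delta_{PB}(X)\}$. Then
$|H|\ge|P|$, and replacing $PB$ by $B$ leaves deficiency at least
$\delta(X)$. This contradicts the definition of $h$.

A \emph{splitting} is a partition of $B$ into parts $V$, each within a right
coset of $M$, such that the sets $XV$ are disjoint. The boundaries of the
parts add up to $s+o(s)$. A part is \emph{small} if $|V|\asymp s$, and
\emph{deep} if both $V$ and its complement in its coset have size $\gg s$. We
claim:
\begin{itemize}
\item[($*$)] if some part is small or deep, then no subgroup $Q\seq XX^{-1}$
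  has $|QX|\asymp|Q|\asymp s$ and $QXV=XV$ for all parts $V$.
\end{itemize}
For such a $Q$, the group $P:=\bigcap_{x\in X}x^{-1}Qx$ is an intersection of
$O(1)$ conjugates and satisfies $XPB=XB$. If $V$ is small, then each $xV$
meets $O(1)$ right cosets of $Q$. So $V$ meets $O(1)$ right cosets of $P$, and
$|P|\gtrsim s$. If $V$ is deep, then $|QxQ|=O(s)$ by Lemma~\ref{l:cut}, and
again $|P|\gtrsim s$. This proves ($*$).

\step2{No splitting has two open parts}
Otherwise Lemma~\ref{l:olson}(i) shows that there are exactly two, each with
boundary $s/2+o(s)$ and hence of size $\gtrsim s$. It also shows that $X$
misses only $o(s)$ elements of a union $QX$ or $XQ$ of two cosets of a
subgroup $Q\le M$. Let $V$ be an open part. By Theorem~\ref{t:K}, every
element of $XV$ has $\gtrsim s$ representations.

Suppose $|XQ\stm X|=o(s)$. A right coset of $Q$ in which $V$ has more than
$|XQ\stm X|$ elements contributes nothing to $XQV\stm XV$. Any other coset
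meeting $V$ contributes $o(s)$, and adds $\gtrsim s$ to the boundary. So
$|XQV\stm XV|=o(s)$. By Theorem~\ref{t:K}, every element of $(XQ)V$ has
$\gtrsim s$ representations, whence $XQV=XV$. Thus $XQB=XB$, against Step~1.

Suppose $|QX\stm X|=o(s)$. Then $QXV=XV$ for every part $V$. By ($*$), no
part is small or deep. Hence $M$ is finite, $|M|\gg s$, and
$|MB\stm B|=O(s)$. Now $MB\ne G$ and $\delta(M)\gg\rho$, against the
definition of $h$.

\step3{The size of $X$}
At most one piece of $B$ is open. If $M$ is finite, then
$\delta(M)\ge\delta(X)$ by Lemma~\ref{l:olson}(ii), so $MB=G$ and
$|G\stm B|\le|M|+r$. This forces $M=G$. If $M$ is infinite, every piece is
open. In both cases we can translate so that $1\in B\seq M$. Let
$Q:=\{g\colon gX=X\}$, and recall that $|X\cap gX|<s_0$ for $g\notin Q$.

Suppose $s\gg|B|$. Since $|XB\stm X|=O(|B|)$, for all but $o(s)$ elements
$x\in X$ the set $x^{-1}X$ contains two thirds of $B$. These sets must
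coincide. So $|Q|>s/2$ and $X=Q$, against the definition of $h$.

Thus $B$ is small or deep, and $|Q|=o(s)$ by ($*$). Consider
$$ E:=\sum_g|X\cap gX|^2\le(|Q|+s_0)s^2. $$
If $B$ is small, then $|XB|=O(s)$. If $B$ is deep, then $|XX^{-1}|=O(s)$ by
Lemma~\ref{l:cut}. In either case the Cauchy--Schwarz inequality gives
$E\gtrsim s^3$. Therefore $s=O(s_0)$, and $B$ is deep.

\step4{Conclusion}
By Lemma~\ref{l:cut}, $B$ is within $O(s)$ of a union of $O(1)$ sets $Fu^J$.
We may assume that these sets, and the gaps between them, have size $\gg s$.
As $|XB\stm B|=O(s)$, the elements of $B$ in the gaps lie within bounded
$S$-distance of $O(1)$ points. Separating $B$ at stretches of unbounded
length which it does not meet gives a splitting with all parts open. By
Step~2, $B$ is obtained by removing $O(s)$ elements from a single set $Fu^J$.

This property survives inversion, so we return to the original pair. Each
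left coset of $M$ meeting $A$ contributes at least $|B|-h$ to $|AB|-|A|$.
Hence there is only one, and Lemma~\ref{l:partner} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:tf}]
Here $h=1$, and Theorem~\ref{t:vosper} places $A$ and $B$ in cosets $x\gen u$
and $\gen uy$. In $\Z$ the conclusion holds as soon as $|A|,|B|\ge r+4$, by
the $3k-4$ theorem \cite[Chapter~7]{G2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:prim}]
Let $G$ be the automorphism group and $G_0$ the stabilizer of a vertex $v$.
Let $A$ consist of the elements taking $v$ into $Y$, and $B$ of those taking
$v$ to itself or to an out-neighbour. Writing $|W|=d+1+e$, we have
\eqref{e:r} with $r=e|G_0|$. Since $B=G_0BG_0$, any subgroup $H$ satisfies
$\delta(HG_0)=\delta(H)+|HG_0\stm H|$, and likewise on the other side. As
$G_0$ is maximal, Lemma~\ref{l:atom} gives $k(B)=|G_0|$, so $e\ge-1$. The same
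identity shows that a subgroup counted by $h$ equals $G_0$ or has order at
most $(e+1)|G_0|$. Thus $h+|r|\le2(e+2)|G_0|$.

If $\min\{|Y|,|Z|,d\}>2K_0(e+2)$, then Theorem~\ref{t:vosper} applies, with
$M=G$ and $NB\ne G$. The normal subgroup $N$ is intransitive, hence trivial.
But a primitive cyclic or dihedral group has prime degree.
\end{proof}

We turn to Theorem~\ref{t:main}. Fix $t\ge1$, and consider trios $T$ with a
distinguished member $D$. If $G$ is infinite, we require that $D$ be
cofinite, and that no translation put the other two members into the same
proper subgroup. Let $\pi(T)$ be the least value of $|(G\stm D)\sd S|$, over
all unions $S$ of cosets of finite subgroups of order greater than $t$.

Let $q$ be an absolute constant, to be specified in Step~3 below. A trio $T'$
is \emph{adapted} to $T$ if $G$ is infinite, or if $X'\seq XP$ for all
corresponding members $X,X'$ and all normal subgroups $P$ of index at most
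$q$. We write $T\cap M$ for the triple of intersections with a subgroup $M$,
regarded in the group $M$.

\begin{proposition}\label{p:step}
There is an absolute constant $K$ such that, if $\delta(T)=1-r$ with $r\ge1$
and $\pi(T)\ge K(r+t)$, then one of the following holds.
\begin{itemize}
\item[(a)] Some critical trio adapted to $T$ is within distance $K(r+t)$ of
  $T$.
\item[(b)] After a translation, there are a finite subgroup $M\ne G$ meeting
  all members of $T$, and a trio $T^+$ which contains $T$, is adapted to $T$,
  and agrees with $T$ on $M$, such that:
  \begin{itemize}
  \item $\delta(T^+)=\delta(T\cap M)\le t$;
  \item every element outside $M\cup D^+$ lies in a coset, disjoint from
    $D^+$, of a finite subgroup of order greater than $t$;
  \item replacing $T\cap M$ in $T^+$ by any trio of $M$ adapted to $T\cap M$
    gives a trio.
  \end{itemize}
\end{itemize}
\end{proposition}

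\begin{proof}[Proof of Theorem \ref{t:main}]
We show that (a) always holds under the hypotheses of the proposition, by
induction on $|G|$, with infinite groups treated last. In case (b) write
$\delta(T\cap M)=1-r_0$, so that $T^+$ is at distance $r-r_0$ from $T$. If
$r_0\le0$, take $T^+$. Otherwise
$$ \pi(T\cap M)\ge\pi(T)-(r-r_0)\ge K(r_0+t). $$
Substitute into $T^+$ the critical trio of $M$ given by induction. The result
is critical, adapted to $T$, and at distance at most
$(r-r_0)+K(r_0+t)\le K(r+t)$.

Now let $A,B$ be as in the theorem. We may assume that $1\in A\cap B$, that
$A\cup B$ generates $G$, that the pair is not critical, and that $AB\ne G$,
since otherwise (i) holds. Apply the above with $t=r$ to $(A,B,D)$, where
$D:=(G\stm AB)^{-1}$.
\end{proof}

It remains to prove Proposition~\ref{p:step}. In the ultraproduct, put
$\rho:=r+t$; thus $\pi(T)\gg\rho$. Call a subgroup or a coset \emph{large} if
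it is finite and of size $\gg\rho$. Deleting elements preserves adaptedness.
So does filling a large coset of which only $O(\rho)$ elements are missing.

\begin{lemma}\label{l:fill}
Let $(X\cup\{x\},Y,Z)$ be a trio of deficiency at least $-O(\rho)$, where
$X=XQ$ for a large subgroup $Q$, and $x\notin X$. Put $\Pi:=(X\cup xQ)Y$.
Suppose that the triple $(X\cup xQ,\,QY,\,(G\stm\Pi)^{-1})$ has deficiency
$|Q|$, and that $G\stm\Pi$ and $XY\cap xQY$ are unions of large cosets. Then
adding $O(\rho)$ elements gives an adapted critical trio. The sets $X$ and
$G\stm\Pi$ may be empty.
\end{lemma}

\begin{proof}
Add $(G\stm\Pi)^{-1}$ to $Z$. For each $w\in xQY\stm(xY\cup Z^{-1})$, add
either $x^{-1}w$ to $Y$ or $w^{-1}$ to $Z$, the latter being allowed only if
$w\notin XY$. Any such choice gives a trio of deficiency $1$, so only
$O(\rho)$ elements are added. The forced additions fill large cosets. If
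neither option for some $w$ were adapted, then $xY\cup Z^{-1}$ would miss a
coset in $xQY$ of size at least $|Q|/q^2$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:step}]
Write $T=(A,B,C)$.

\step1{First reductions}
Call $x\notin D$ \emph{aperiodic} if $D$ meets every coset through $x$ of a
finite subgroup of order greater than $t$. There are at least $\pi(T)$ such
elements. A \emph{mark} is a triple $(a,b,c)$ with $abc=1$, whose entry in
the place of $D$ is aperiodic, and whose other entries lie in the respective
members of $T$. If $r$ aperiodic elements occur in no mark, then adding them
to $D$ gives (a). So assume that there are fewer, and translate a mark to
$(1,1,1)$. Then every member meets every finite subgroup $M$ of order greater
than $t$, and for cyclically consecutive members $X,Y$,
\begin{equation}\label{e:mark}
  |(X\cap M)(Y\cap M)|\ge|X\cap M|+|Y\cap M|-t.
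\end{equation}
Otherwise, enlarging the remaining member inside $M$ would give a triple of
deficiency greater than $t$, with $1$ outside its product. By
Theorem~\ref{t:D}, applied to its two undistinguished members, some subgroup
of order greater than $t$ would miss $D$. For infinite $M$, the same argument
proves \eqref{e:mark} for the two finite members.

We shall use this as follows. Suppose $B$ is finite, and $A_0$ is a finite
intersection of $A$ with a subgroup, with $|A_0|\gg\rho$ and
$\delta_B(A_0)\ge-O(\rho)$. Let $M:=\gen{A_0^{-1}A_0}$; then $A_0=A\cap M$. By
\eqref{e:mark}, the pieces of $B$ outside $M$ have total boundary $O(\rho)$,
so none of them is open:
\begin{equation}\label{e:outside}
  A_0(B\stm M)=MB\stm M,\qquad|MB\stm(M\cup B)|=O(\rho).
\end{equation}

If some member has $O(\rho)$ elements, shrink it to one element. We obtain
(a) from Lemma~\ref{l:fill} with $Q=G$ when $G$ is finite, and by enlarging
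$D$ when $G$ is infinite. So all members have size $\gg\rho$.

Suppose some member lies in a coset of a proper subgroup. By symmetry, let it
be $A$, with $B$ finite, and apply \eqref{e:outside} to $A_0=A$. If $M$ were
infinite, then $B\seq M$, which is excluded. So $M$ is finite, and adding
$MB\stm M$ to $B$ and $(G\stm MB)^{-1}$ to $C$ gives (b). From now on no
member lies in a coset of a proper subgroup.

\step2{Choice of a subgroup}
Let $B$ be a smallest member and $k:=k(B)$. We find a large subgroup $H$ such
that, after inverting if necessary,
\begin{equation}\label{e:H}
  HB\ne G,\qquad\delta(H)\ge k-O(\rho),
\end{equation}
and either $|B|\le4K_0|H|$, or $G$ is as in Section~\ref{s:intro} and
$B\seq Fu^J$, where both $|F|$ and $|Fu^J\stm B|$ are at most $2K_0|H|$.

If $k=O(\rho)$, apply Theorem~\ref{t:vosper} to $B$ and another finite
member. When $h\gg\rho$, take a subgroup of order $h$ as in that theorem. When
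$h=O(\rho)$, the progression pair gives (a); it is adapted because each member
of $T$ meets every coset of every subgroup of bounded index.

If $k\gg\rho$, take a subgroup $H_1$ with $\delta(H_1)=k$, inverting if
necessary. When $|B|\le2|H_1|$, put $H:=H_1$. Otherwise
$|(A\cup H_1)^*|\ge|C|-|H_1|\ge|B|/2$, and $\delta(A\cup H_1)\ge k-\rho$ by
\eqref{e:super} and \eqref{e:mark}. Apply Theorem~\ref{t:vosper} to this
trio, and take a subgroup of order $h\ge|H_1|$.

Write $HB=Hb_1\cup\dots\cup Hb_n$, with $b_i\in B$, and let
$B_i:=B\cap Hb_i$. We have $n\ge2$ and $|HB\stm B|\le|H|+O(\rho)$. So all
but at most one of the $B_i$ are \emph{dense}, meaning $|B_i|\ge|H|/3$.

\step3{Regular sets}
Two finite subgroups are \emph{commensurable} if their intersection has
bounded index in both. Call a set \emph{regular} if it is invariant under
right multiplication by a subgroup commensurable with every $b_i^{-1}Hb_i$.
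Regular sets are closed under Boolean operations and are unions of large
cosets. The sizes of two finite regular sets are equal or differ by
$\gtrsim|H|$. The intersection of a regular set with $Hb_i$ is invariant on
the left under a normal subgroup of $H$ of bounded index.

\emph{Claim.} Let $P\le H$ have bounded index. Suppose $Y=YP\seq AH$ and
$B'=PB'\seq HB$, with $|A\stm Y|+|B\stm B'|=O(|H|)$. Then $YB'$, $Yb$, $aB'$
and $aPb$ are regular for all $a\in AH$ and $b\in HB$.

Suppose first that $|B|\gg|H|$. By Step~2 and Lemma~\ref{l:partner}, $A$ and
$B$ are obtained from sets $u^IF$ and $Fu^J$ by removing $O(|H|)$ elements.
Since $H$ nearly preserves $B$, it lies in the cosets $Fu^i$ with
$i=O(|H|/|F|)$. Its rotations therefore lie in $N$, so $H$ is commensurable
with $N$. The sets $Y$ and $B'$ have the same description as $A$ and $B$, with
slightly longer arcs. Counting representations, we see that $YB'$ contains
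all $N$-cosets in the product of the two progressions except $O(1)$ near its
ends. Each of these receives $O(1)$ cosets $yPb$. Thus each set in the claim
is a union of $N$-cosets and of $O(1)$ cosets of subgroups of bounded index in
$N$, and so is regular.

Now let $|B|=O(|H|)$. It suffices to show that the groups $b_i^{-1}Hb_i$ are
commensurable with each other. This is clear if $|G|=O(|H|)$, so assume
$|G|\gg|H|$.

If $|A|,|C|\gg|H|$, then Lemma~\ref{l:cut}, applied with a translate of $B$
or $B^{-1}$ as $X$, gives $|(BB^{-1})^3|=O(|H|)$. As $BB^{-1}$ contains a
third of $H$, we get $|H\cap xHx^{-1}|\gtrsim|H|$ for $x=b_ib_j^{-1}$.

If $|A|=O(|H|)$, then $A$ meets $O(1)$ left cosets of $H$, because some $B_i$
is dense. Adjoining them in turn, starting with $H$, we get
$\delta(AH)\ge\delta(H)-O(\rho)$ from \eqref{e:super}, \eqref{e:mark} and
\eqref{e:H}. That is,
$$ |AHB|\le|AH|+|HB|-|H|+O(\rho). $$
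If there are several commensurability classes, split $HB=U_1\cup U_2$
accordingly. Then $|AU_1\cap AU_2|=o(|H|)$, while $|AU_i|\ge|U_i|+|AH|/2$ by
Lemma~\ref{l:olson}(i). This is a contradiction.

If $|C|=O(|H|)$, then $|BC|=O(|H|)$, so $C$ meets $O(1)$ right cosets of
$b_i^{-1}Hb_i$ whenever $B_i$ is dense. As $|C|\ge|B|\ge|H|-O(\rho)$, these
groups are commensurable. If $B_1$ is not dense and its group is not
commensurable with them, then $b_1C$ meets $(B\stm B_1)C$ in $o(|H|)$
elements. Lemma~\ref{l:olson}(i) now gives
$$ |BC|\ge|B|-|B_1|+3|C|/2-o(|H|), $$
again a contradiction. The claim follows.

In particular, $H\cap(A\stm H)HB$ is a union of cosets of a normal subgroup
of $H$ of bounded index. This index has an absolute bound. For the constants
$4K_0$ and $2K_0$ in Step~2 are absolute, and we have used only that the
errors $O(\rho)$ are $o(|H|)$; so if no bound existed, a diagonal sequence
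would contradict the claim. We take this bound as $q$.

\step4{Filling the cosets of $H$}
For each left coset $R$ of $H$ meeting $A$, put $A_R:=A\cap R$ and
$$ c_R:=\delta(H)-\delta(A_R),\quad Z_R:=RB\stm A_RB,\quad
   W_R:=RB\stm(A\stm R)HB. $$
Let $Z:=AHB\stm AB$ and $\omega:=\sum|Z_R|-|Z|$. Since
$|Z_R|=|R\stm A|-c_R$,
\begin{equation}\label{e:id}
  \delta(A)=\delta(AH)-\sum_Rc_R-\omega,\qquad\omega\ge|Z_R\stm W_R|.
\end{equation}
We show that the negative $c_R$ have sum $-O(\rho)$.

Let $k\gg\rho$. By \eqref{e:super}, among the non-empty subsets of $H$
maximizing $\delta$ there is a smallest one containing $1$, and it is a
subgroup $H_0$. For any subgroup $Q\le H$, the difference
\begin{equation}\label{e:mult}
  \delta(H)-\delta(Q)=|H|-|Q|-|HB\stm QB|
\end{equation}
is a multiple of $|Q|$, and it is non-negative since $|HB\stm B|<|H|$. Hence
$\delta(H_0)=\delta(H)$, and all $c_R\ge0$.

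Let $k=O(\rho)$. Each $c_R$ is at least $-O(\rho)$. If $|A_R|\ge0.9|H|$, then
at most one piece of $B$ is open for a translate of $A_R$, and $c_R\ge0$ by
Lemma~\ref{l:olson}(ii). So it suffices to see that
\begin{equation}\label{e:few}
  \text{only $O(1)$ cosets $R$ meeting $A$ have }|R\stm A|\gtrsim|H|,
\end{equation}
for each fixed implied constant. When $|B|\gg|H|$, this follows from the
description of $A$ in Step~3. Otherwise $n=O(1)$, and $\delta(A_R)\le k$
gives
$$ \sum_i(|A_RB_i|-|A_R|)\ge(n-1)|R\stm A|-O(\rho). $$
The left sides add up to at most $n(|B|+r)$, which proves \eqref{e:few}.

By \eqref{e:mark}, $c_H\ge\delta(H)-t$. So \eqref{e:id} gives
$\delta(AH)-\omega\ge\delta(H)-O(\rho)$. If
$\delta(AH)\le\delta(H)+O(\rho)$, then regularity and \eqref{e:id} yield
\begin{equation}\label{e:tight}
  \delta(AH)=\delta(H),\qquad\omega=O(\rho),\qquad\delta(A_H)=O(\rho).
\end{equation}
By \eqref{e:H} this applies unless $AHB=G$ and $\delta(AH)=\delta(H)+j|H|$
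with an integer $j\ge1$. In that case $A$ misses exactly $n-1-j$ cosets, so
each element of $G$ lies in at least $j+1$ of the sets $RB$. Hence
$\omega\ge j|Z|$, where $|Z|\ge|C|\ge(n-1)|H|+\delta(H)$. This leaves only
the following exceptional case:
\begin{equation}\label{e:exc}
\begin{gathered}
  k=O(\rho),\qquad n=2,\qquad AH=G,\qquad\delta(A_H)=O(\rho),\\
  |Z|=|H|+O(\rho),\qquad|Z_H\stm Z|=O(\rho).
\end{gathered}
\end{equation}

\step5{The case $k\gg\rho$}
Here \eqref{e:tight} holds. Put $k':=\delta(H)$. Since $\delta(Q)\le|Q|$, it
follows from \eqref{e:mult} that a subgroup $Q\le H$ with
$\delta(Q)\ge k'-O(\rho)$ has $\delta(Q)=k'$ and contains $H_0$.

Let $1\in Y\seq H$ and $\delta(Y)\ge k'-O(\rho)$. We claim that
\begin{itemize}
\item[(1)] $YH_0B=YB$ and $\delta(YH_0)=k'$;
\item[(2)] $HB\stm YB$ is a union of large cosets, each within some $Hb_i$;
\item[(3)] $(YH_0\stm H_0)B\cap H_0B$ is a union of right cosets of $H_0$.
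\end{itemize}
Let $L:=\gen Y$. As $\delta(Y)>0$, at most one piece of $B$ is open, and
Lemma~\ref{l:olson}(ii) gives $\delta(L)=k'$. If no piece is open, put
$Q:=L$. If $V$ is open, put $Q:=\gen{VV^{-1}}$. In the latter case
$|V|\ge k'$ and $|YV|-|Y|=O(\rho)$, so $YV=YQV$ by Lemma~\ref{l:olson}(i).
Also $\delta(Q)\ge\delta(L)$, as $V$ lies in one coset of $Q$. In both cases
$YQB=YB$, $\delta(YQ)=k'$ and $Q\ge H_0$. Thus $|YQ\stm Y|=O(\rho)$, so
$YQ=YH_0$. This gives (1) and (2).

For (3), let $U$ be a piece of $B$. If $U$ lies in one right coset of $Q$,
then only $(Q\stm H_0)U$ matters. This set misses $H_0U$ if $U$ lies in one
coset of $H_0$, and equals $QU$ otherwise. Any other piece misses fewer than
$|Q|$ elements of its coset of $L$, since $\delta(L)>0$. As $YQ\ne Q$ in that
case, $(YQ\stm H_0)U=LU$. This proves (3).

Now $\delta(A\cup H_0)\ge k'-\rho$. Apply \eqref{e:id} to $A\cup H_0$: all
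the terms $c_R$, and $\omega$, add up to $O(\rho)$. So the claim applies in
each coset $R$. By (2) and the regularity of $W_R$, each set $Z_R\stm W_R$ is
a union of large cosets, hence empty, and $\omega=0$. Put
$$ A_0:=A\cap H_0,\qquad A_1:=AH_0\stm H_0,\qquad\Omega:=A_1B\cap H_0B. $$
We have shown that $|A_1\stm A|=O(\rho)$, that $\delta(AH_0)=k'$, and that
$G\stm AH_0B$ is a union of large cosets. By (3) and regularity, each
$\Omega\cap Hb_i$ is invariant on the left under a subgroup of $H_0$ of
bounded index. For $\Omega\cap H$, this subgroup can be taken normal and of
index at most $q$. Every right coset of $H_0$ meeting $B$ contains at least
$k'$ of its elements, so $A_1B\seq AB$. Consequently
$$ 1-r\le\delta(A_0\cup A_1)=\delta(A_0)-|\Omega\stm A_0B|. $$
By \eqref{e:mark}, both $\delta(A_0)$ and $|\Omega\stm A_0B|$ are $O(\rho)$.

If $|A_0|=O(\rho)$, then (a) follows from Lemma~\ref{l:fill} with $X=A_1$,
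$x\in A_0$ and $Q=H_0$. Otherwise take $M$ as in \eqref{e:outside}. The set
$\Omega\stm MB$ is a union of large cosets, hence empty. Let
$$ T^+:=\bigl(A_0\cup A_1,\ B\cup(MB\stm M),\
               C\cup(G\stm(AB\cup M))^{-1}\bigr). $$
This is a trio, and $G\stm(AB\cup M)$ is the disjoint union of $G\stm AH_0B$
and $H_0B\stm MB$. Therefore
$$ \delta(T^+)-\delta(T\cap M)=\delta(AH_0)-\delta(H_0)=0. $$
Only $O(\rho)$ elements were added, and they fill large cosets. Outside $M$,
the complement of each member of $T^+$ is covered by cosets of conjugates of
$H_0$ or $M$ which miss that member. Finally, a trio $(A',B',C')$ of $M$ can
be substituted as long as $C'^{-1}$ misses $\Omega$. This holds for adapted
trios, by the choice of $q$. We have obtained (b).

\step6{The case $k=O(\rho)$}
We shall obtain (a). Here $|HB\stm B|=|H|+O(\rho)$.

\step{6.1}{If $|A_H|=o(|H|)$, then \eqref{e:exc} is impossible}
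Write $\approx$ for equality up to $o(|H|)$. Call $xb_1^{-1}H$ and
$xb_2^{-1}H$ the \emph{ends} of $x$. If $x\in Z$, then $A$ misses the subset
$xB_i^{-1}$ of the $i$th end. We have $|G\stm A|\approx2|H|$, so $A$ misses
$\approx|H|$ elements outside $H$. Also
$|Z\cap Hb_i|\approx|H|-|B_i|\approx|B_{3-i}|$.

Let $|B_2|\ge|B_1|$. If all elements of $Z\cap Hb_1$ have the same second end
$R$, then they lie in $Rb_2\stm A_RB_2$, which has at most $|H|-|B_2|$
elements. If they do not, then $A$ misses $2|B_2|$ elements outside $H$.
Either way $|B_1|\approx|B_2|\approx|H|/2$. Hence at most two cosets other
than $H$ are ends of elements of $Z$. If there is just one, say $R$, then $Z$
lies in a coset of the stabilizer of $\{H,R\}$. This subgroup has order at
most $2|H|<|G|$, contrary to Step~1.

So there are two, each with $|A_R|\approx|H|/2$. Fix $i$. For one of them, the
set $U:=Z\cap Rb_i$ has size $\gtrsim|H|$. For each $x\in U$, the disjoint sets
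$A_R$ and $xB_i^{-1}$ nearly fill $R$. So left multiplication by $U^{-1}U$
nearly preserves $B_i^{-1}$. The set $U^{-1}U$ generates, in $O(1)$ steps, a
subgroup of bounded index in $b_i^{-1}Hb_i$. Hence $B_i$ is within $o(|H|)$ of
a set $B_i'=PB_i'$, with $P$ normal of bounded index in $H$. The set
$A':=R\stm xB_i'^{-1}$ does not depend on $x\in U$, and is within $o(|H|)$ of
$A_R$. If $b\in B_i\stm B_i'$, then $U\seq A'b$, so $A_Rb$ meets $U$, which is
absurd. Thus $B_i\seq B_i'$. With the same $P$ for $i=1,2$, we get
$\delta(P)\approx|P|\gg k$, a contradiction.

\step{6.2}{The set $B$ is nearly periodic}
We show that, for a suitable choice of the mark, there are a subgroup
$P\le H$ of bounded index, a set $B'=PB'\seq HB$ with $|B\sd B'|=O(\rho)$, and
$b\in B\stm B'$, such that
\begin{equation}\label{e:private}
  A'Pb\not\seq A'B'.
\end{equation}
Here $A'$ is obtained from $A$ by discarding each left coset of $P$ outside
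$H$ which contains at most $|B'\stm B|$ elements of $A$. Note that
$B\not\seq B'$ is automatic, since $\delta(P)\le k$. A change of mark requires
only a translation $(A,B)\mapsto(xA,Bz)$, which does not affect $H$.

If $|A_H|=o(|H|)$, then \eqref{e:tight} holds. Put $W:=W_H$. From
$\delta((A\stm H)H)\le k$ and \eqref{e:id},
\begin{equation}\label{e:W}
  |W|\le|H|+O(\rho),\qquad|Z_H\stm W|=O(\rho).
\end{equation}
Being regular, $W$ meets $O(1)$ cosets $Hb_i$. So $W=PW$ for some $P$ normal
of bounded index in $H$.

Suppose $|A_H|=O(\rho)$. By \eqref{e:W}, $W$ is within $O(\rho)$ of
$HB\stm aB$ for each $a\in A_H$. The set $B':=a^{-1}(HB\stm W)$ is therefore
independent of $a$. Then $AB'$ misses $W$, while $ab\in W$. This gives
\eqref{e:private}.

Suppose $|A_H|\gg\rho$, and take $M$ as in \eqref{e:outside}, with $A_0=A_H$.
Since $\delta(M)\le k$, we have $|B\cap M|=O(\rho)$. If $|M|\gtrsim|H|$, take
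$P:=M$, $B':=MB\stm M$ and $b\in B\cap M$. Then $A'B'\seq AB$, and
\eqref{e:private} holds because $C$ meets $M$.

If $|M|=o(|H|)$, then \eqref{e:W} shows that $W$ is within $o(|H|)$ of
$HB\stm MB$. So $|gW\sd W|=o(|H|)$ for $g\in M$, and hence $MW=W$. If
$M\seq W$, then $W$ is within $O(\rho)$ of $HB\stm B$, and $B':=HB\stm W$
works as above. Otherwise $M$ misses $W$, so $|M\stm A_HB|=O(\rho)$. Then
$A_H$, $B$ and $A_HB$ are within $O(\rho)$ of $M$, $MB\stm M$ and $MB$
respectively.

Suppose every mark $(a,b,c)$ leads to this last outcome. By \eqref{e:few},
only $O(1)$ cosets $R=aH$ occur. The set $G\stm B$, and the sets $R\stm A$ and
$A_RB$ for these $R$, are within $O(\rho)$ of unions of large cosets. All but
$r$ aperiodic elements occur in marks. So $\pi(T)=O(\rho)$, whichever member
is distinguished. This contradiction establishes \eqref{e:private}.

\step{6.3}{Conclusion}
By \eqref{e:few}, $|A\stm A'|=O(\rho)$. Only the case $|A_H|=O(\rho)$, or the
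case $M\seq W$, can contribute to $A'B'\stm AB$, and then $A_HB'$ is a single
translate of $B'$. So $|A'B'\stm AB|=O(\rho)$, and the trio
$$ T':=\bigl(A',\ B'\cup\{b\},\ C\stm(A'B')^{-1}\bigr) $$
is adapted to $T$ and within $O(\rho)$ of it. Put
$$ \lambda:=|A'B'\stm A'Pb|-|B'|=|P|-\delta_{B'\cup Pb}(A'P). $$
Since $A'b\seq A'Pb$, we have $\delta(T')\le1-\lambda$, so
$\lambda\le O(\rho)$. By \eqref{e:private}, some element of
$(A'P)(B'\cup Pb)$ has exactly $|P|$ representations, so $\lambda\ge0$ by
Theorem~\ref{t:K}. Regularity now gives $\lambda=0$. Lemma~\ref{l:fill},
applied to the inverse of $T'$ with $X=B'^{-1}$, $x=b^{-1}$ and $Q=P$,
yields (a).
\end{proof}

\section*{Appendix: On narrow cuts in Cayley graphs}

The argument below uses Hopf's method for counting ends \cite{Ho}. A related
statement for vertex-transitive graphs, with bounds depending on the absolute
size of the cut, is due to DeVos and Mohar \cite{DM}.

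\begin{proof}[Proof of Lemma \ref{l:cut}]
Join $x$ to $gx$ for $g\in S$, so that right multiplications are
automorphisms of the graph.

\step1{Growth}
The function $d(g):=|gV\stm V|$ is symmetric and subadditive, and is $O(s)$
on $S$. Complementation does not change it, so let $|V|\le|M|/2$ in this
step. Choose $J\asymp|V|/s$ with $d\le|V|/4$ on $S^J$. Since
$\sum_g|gV\cap V|=|V|^2$, we have $|S^J|\le4|V|/3<|M|$. So there is a geodesic
of length $J$. Packing balls along it gives $|S^j|\le cjs$ for all standard
$j\ge1$, with one standard $c$.

\step2{A cut}
Let $V':=\{x\colon|Sx\cap V|>|S|/2\}$. Counting edges leaving $V$ gives
$|V\sd V'|=O(s)$. Next to each edge leaving $V'$ there are at least $|S|^2/4$
pairs $(y,y')$ with $y\in V$ and $y'\in S^3y\stm V$. There are only $O(s^2)$
such pairs in all. So the edges leaving $V'$ lie in $O(1)$ balls of bounded
radius.

Let $\Gamma$ be the external group of elements of bounded length. Call a set
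\emph{bounded} if it lies in a ball of bounded radius. Suppose that, in each
coset $\Gamma x$ containing one of our balls, either $V'$ or its complement is
bounded. Changing $O(s)$ elements would then turn $V'$ into $\varnothing$ or
$M$, which is impossible. So, after a right translation, both
$E:=V'\cap\Gamma$ and $\Gamma\stm E$ are unbounded, and the edges between
them lie in a ball $S^R$ with $R$ standard.

\step3{Two ends}
A component of $\Gamma\stm S^R$ which leaves $S^j$ contains at least
$(j-R-3)|S|/3$ elements of $S^{j+1}$. Taking $j=2R+6$, we see that the number
of such components has a bound independent of $R$. In particular, the bounded
components have bounded union. Enlarge $R$ so that the number $m\ge2$ of
unbounded components is as large as possible. Removing also a distant
translate of $S^R$ leaves at least $2m-2$ unbounded components, so $m=2$.
Thus, for each $g\in\Gamma$, the set $Eg$ differs by a bounded set from $E$ or
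from $\Gamma\stm E$.

\step4{The quotient}
The elements of the first kind form a subgroup $\Gamma^+$ of index at most
$2$. On it,
$$ \psi(g):=|Eg\stm E|-|E\stm Eg| $$
is a homomorphism with values $O(s)$, internal on each bounded ball. For
$\tau\in\Gamma\stm\Gamma^+$ we have $\psi(\tau^{-1}g\tau)=-\psi(g)$.

Let $g\in\Gamma^+$ have length $\ell$, large enough that $S^R$ and $S^Rg$ are
disjoint. Each of these balls lies on one side of the other cut. So one of
the four intersections of sides has no boundary, and is empty. Since
$Eg\sd E$ is bounded, $E$ and $Eg$ are nested. Their difference contains the
neighbourhood of a geodesic of length $\ell-O(R)$, whence
$|\psi(g)|\ge(\ell-O(R))|S|/3$.

It follows that, for each standard $c'$, the set
$\{g\colon|\psi(g)|\le c's\}$ is bounded and internal. So $N:=\ker\psi$ is an
internal subgroup of order $O(s)$. It is normalized by $S$, hence normal in
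$M$. Also $\psi$ has a least positive value $\psi(u)$. Induction within these
internal sets shows that $\Gamma^+$ is the union of the cosets $Nu^i$ with
$i=O(s/\psi(u))$. Comparing sizes, $\psi(u)\asymp|N|$. Any
$\tau\in\Gamma\stm\Gamma^+$ inverts $u$ modulo $N$ and has $\tau^2\in N$. As
$S\seq\Gamma$, the group $M/N$ is cyclic or dihedral.

Finally, the sets $Fu^i\cup Fu^{i+1}$ have uniformly bounded diameter. Those
meeting both $V'$ and its complement lie near the $O(1)$ balls of Step~2. This
gives the description of $V$.
\end{proof}

\end{document}
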